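\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Xs}{X^{\ast}}
\newcommand{\Xss}{X^{\ast\ast}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[A characterization of quasi-reflexive Banach spaces]
{A characterization of quasi-reflexive Banach spaces via retractions from the bidual}
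\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1973, W.~J.~Davis and W.~B.~Johnson showed that every non-reflexive Banach space has an equivalent norm which is not a dual norm. Soon afterwards, D.~van Dulst and I.~Singer ruled out norm-one projections from the bidual in the same way. We determine the spaces for which this failure can be made arbitrarily large. We prove that a Banach space $X$ is not quasi-reflexive if and only if, for every $C$, it has an equivalent norm admitting no $C$-Lipschitz retraction of $X^{\ast\ast}$ onto $X$. One can even exclude retractions between the unit balls with any prescribed modulus of continuity. A quasi-reflexive space, by contrast, is $(3+\e)$-complemented in its bidual under every norm, and we show that the number $3$ is optimal. As an application, we obtain a Banach space which is not a uniform retract of its bidual although all of its duals are separable.
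\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The position of a Banach space inside its bidual is a classical subject of renorming theory. A dual space is always the range of a norm-one projection on its bidual, and a reflexive space remains a dual space under every equivalent norm. By the work of W.~J.~Davis and W.~B.~Johnson, strengthened by D.~van Dulst and I.~Singer, no other space behaves like this.

\begin{theorem}[see \cite{DJ1} and \cite{vDS}]\label{thm: classical}
A non-reflexive Banach space $X$ has an equivalent norm for which there is no norm-one projection of $\Xss$ onto $X$. With this norm, $X$ is not isometric to a dual space.
\end{theorem}

A quantitative version, with the lower bound $2$ for the norms of the projections, goes back to B.~V.~Godun (see \cite{Godun}). This leaves the problem of how large the bound can be made. For some particular spaces there is no limit. In the case of $\ell_1$ this can be read off from J.~Lindenstrauss's example of a subspace which is uncomplemented in its bidual (see \cite{L1}). However, that argument depends on a quotient map of $\ell_1$ onto $L_1[0,1]$, and it says nothing about spaces which are close to being reflexive. To our knowledge, the spaces for which the bound can be made arbitrarily large have not been identified.

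The problem also has a non-linear side. In 1964, J.~Lindenstrauss showed that $c_0$ is a $2$-Lipschitz retract of $\ell_\infty$, in which it is not complemented, and he asked whether every Banach space is a Lipschitz retract of its bidual (see \cite{L2} and \cite[Chapter~7]{BL}). N.~J.~Kalton found a non-separable space whose unit ball is not even a uniform retract of the bidual ball (see \cite{K11}, and \cite{GLZ} for a survey). One may therefore ask on which spaces a renorming can spoil the non-linear retractions too.

We show that the two problems have the same answer. Recall that $X$ is \emph{quasi-reflexive (of order $n$)} if $\Xss/X$ has finite dimension (equal to $n$), see \cite{CY}. The James space $J$ is quasi-reflexive of order one (see \cite{James}).

\begin{theorem*}
Let $X$ be a Banach space. If $X$ is not quasi-reflexive, then for every $C\ge1$ it has an equivalent norm for which there is no $C$-Lipschitz retraction of $\Xss$ onto $X$. If $X$ is quasi-reflexive, then for every equivalent norm and every $\e>0$ there is a linear projection of $\Xss$ onto $X$ of norm at most $3+\e$. No number smaller than $3$ works for all quasi-reflexive spaces.
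\end{theorem*}

The upper bound is a routine consequence of local reflexivity, so the content lies in the first and the last assertion. The first one requires no separability or approximation property. It applies to $c_0$ and to $\ell_\infty$, and equally to $\ell_2(J)$, for which the quotient of the bidual by the space is a Hilbert space.

Three older ideas enter the proof. We start from a triangular system of vectors and functionals of the kind used in non-quasi-reflexive spaces by W.~J.~Davis and J.~Lindenstrauss \cite{DL} and by W.~J.~Davis and W.~B.~Johnson \cite{DJ2}. We give one seminorm a much larger weight than the rest of the norm, in the spirit of the renormings of T.~Figiel and W.~B.~Johnson \cite{FJ}. Finally, we apply Ramsey's theorem to interlacing sets, a method due to N.~J.~Kalton (see \cite{K07} and \cite{K11}). In his arguments the interlacing sets range over an infinite set, whereas a renorming of a general space only lets us control sums with a bounded number of terms. We therefore use a finite interlacing configuration and send its positions to infinity one after another.

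The paper is arranged as follows. Section~\ref{sec: preliminaries} contains the standard tools and the construction of the triangular system. In Section~\ref{sec: main} we prove the characterization, in a form which also covers uniformly continuous retractions (see Theorem~\ref{thm: main}). In Section~\ref{sec: sums} we pass to direct sums, which yield separable counterexamples to Lindenstrauss's question. Our point there is not their bare existence, but that they can be built from any separable non-quasi-reflexive space and can have all their duals separable (see Example~\ref{ex: separable duals}). The optimality of the number $3$ is proved in Section~\ref{sec: three}, and Section~\ref{sec: questions} lists some remaining questions.

All Banach spaces are real. We write $B_X$ for the closed unit ball of $X$, regard $X$ as a subspace of $\Xss$, and denote by $q\colon\Xss\to\Xss/X$ the quotient map. An equivalent norm on $X$ and its bidual norm are denoted by the same symbol. We put $[M]:=\{1,\dots,M\}$ and let $c_{00}(I)$ be the space of finitely supported real functions on $I$. A free ultrafilter $\U$ on $\N=\{1,2,\dots\}$ is fixed throughout.

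\section{Preliminaries}\label{sec: preliminaries}

\begin{definition}
A \emph{modulus} is a non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$ such that $\omega(t)\to0$ as $t\to0$. We say that a Banach space $X$ \emph{admits an $\omega$-retraction} if there is a map $r\colon B_{\Xss}\to B_X$ which is the identity on $B_X$ and satisfies
\[
\|r(a)-r(b)\|\le\omega(\|a-b\|)\quad\text{for all }a,b\in B_{\Xss}.
\]
\end{definition}

Thus $B_X$ is a uniform retract of $B_{\Xss}$ exactly when $X$ admits an $\omega$-retraction for some modulus $\omega$.

\begin{remark}\label{rem: elementary}
Let $X$ be a Banach space.
\begin{enumerate}
\item[$(a)$] The radial retraction of $X$ onto $B_X$ is $2$-Lipschitz. Hence a uniformly continuous retraction of $\Xss$ onto $X$ gives an $\omega$-retraction for some $\omega$, and a $C$-Lipschitz one gives an $\omega$-retraction with $\omega(t)=2Ct$.
\item[$(b)$] Let $T\colon X\to W^\ast$ be an onto isomorphism and $\pi\colon W^{\ast\ast\ast}\to W^\ast$ the canonical projection. Then $T^{-1}\pi T^{\ast\ast}$ is a projection of $\Xss$ onto $X$ of norm at most $\|T\|\|T^{-1}\|$.
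\item[$(c)$] Let $\pi$ be a norm-one projection of $X$ onto a subspace $Y$ and $i\colon Y\to X$ the inclusion. If $r$ is an $\omega$-retraction for $X$, then $\pi\circ r\circ i^{\ast\ast}$ is an $\omega$-retraction for $Y$.
\end{enumerate}
\end{remark}

We shall use three classical results (see \cite{AK} and \cite{JRZ} for the first two).

\smallskip
\noindent\emph{Helly's lemma.} If $a\in\Xss$, $c>\|a\|$ and $F\subset\Xs$ is finite, then there is $x\in X$ with $\|x\|<c$ and $f(x)=a(f)$ for all $f\in F$.

\smallskip
\noindent\emph{The principle of local reflexivity.} If $E\subset\Xss$ is a finite-dimensional subspace and $\delta>0$, then there is a linear map $U\colon E\to X$ with $\|U\|\le1+\delta$ which is the identity on $E\cap X$.

\smallskip
\noindent\emph{Ramsey's theorem} \cite{Ramsey}. Given $h,s,c\in\N$, there is $M$ such that, for every colouring of the $s$-element subsets of $[M]$ with $c$ colours, some $h$-element set $H\subset[M]$ has all its $s$-element subsets of the same colour.

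\smallskip
The size of $\Xss/X$ enters our renormings only through the next lemma. Systems of this type are known (compare \cite{DJ2} and \cite{DL}), and we prove the version that we need.

\begin{lemma}\label{lem: system}
Let $X$ be a Banach space. Suppose that either $I=[n]$ and $\dim\Xss/X\ge n$, or $I=\N$ and $\Xss/X$ is infinite-dimensional. Then there are vectors $x_{j,m}\in X$ $(j\in I$, $m\ge j)$ and functionals $f_{k,t}\in\Xs$ $(k\in I$, $t\ge k)$ such that
\begin{enumerate}
\item[$(a)$] $\|x_{j,m}\|\le4$ for all $j,m$, and $\sup_{k,t}\|f_{k,t}\|<\infty$;
\item[$(b)$] $f_{k,t}(x_{j,m})=1$ if $k=j$ and $t\le m$, and $f_{k,t}(x_{j,m})=0$ otherwise;
\item[$(c)$] $\lim_{t,\U}f_{k,t}(x)=0$ for all $k\in I$ and $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a normalized basic sequence $(u_j)_{j\in I}$ in $\Xss/X$. By the Hahn--Banach theorem there are $K>0$ and $\psi_k\in(\Xss/X)^\ast$ with $\|\psi_k\|<K$ and $\psi_k(u_j)=\delta_{jk}$. We proceed by induction on $t\in\N$, choosing auxiliary elements $e_j\in\Xss$ along the way. Stage $t$ consists of three steps.

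First, if $t\in I$, pick $e\in\Xss$ with $qe=u_t$ and $\|e\|<2$. Helly's lemma gives $x\in X$ with $\|x\|<2$ which agrees with $e$ on the finitely many functionals $f_{k,s}$ with $s<t$. Put $e_t:=e-x$. Then $qe_t=u_t$, $\|e_t\|<4$, and $e_t(f_{k,s})=0$ whenever $s<t$.

Secondly, for each $k\in I$ with $k\le t$, apply Helly's lemma in the space $\Xs$ to $\psi_k\circ q\in X^{\ast\ast\ast}$. This gives $f_{k,t}\in\Xs$ with $\|f_{k,t}\|<K$ such that $e_j(f_{k,t})=\delta_{jk}$ for all $j\in I$ with $j\le t$, and $f_{k,t}(x_{j,m})=0$ whenever $m<t$.

Thirdly, for each $j\in I$ with $j\le t$, use Helly's lemma to find $x_{j,t}\in X$ with $\|x_{j,t}\|<4$ which agrees with $e_j$ on all $f_{k,s}$ with $s\le t$.

Condition $(a)$ is clear, and so is $(b)$ for $t>m$. If $t\le m$, then $f_{k,t}(x_{j,m})=e_j(f_{k,t})$. For $j\le t$ this equals $\delta_{jk}$ by the second step. For $j>t$ it equals $0$ by the first step, and in that case $j\ne k$. Hence $(b)$ holds.

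Finally, the weak$^\ast$ limit $g_k:=\lim_{t,\U}f_{k,t}$ vanishes at every $x_{j,m}$. Replacing $f_{k,t}$ by $f_{k,t}-g_k$, we keep $(a)$ and $(b)$ and obtain $(c)$.
\end{proof}

Given such a system, for $z\in c_{00}(I)$ and $m\ge\max\supp(z)$ we put
\begin{equation}\label{eq: S}
x_m(z):=\sum_{j\in\supp(z)}z(j)x_{j,m}\in X,\qquad
Sz:=w^\ast\text{-}\lim_{m,\U}x_m(z)\in\Xss.
\end{equation}
The map $S\colon c_{00}(I)\to\Xss$ is linear, and by Lemma~\ref{lem: system}(b),
\begin{equation}\label{eq: values}
f_{k,t}(x_m(z))=
\begin{cases}
z(k)&\text{if }t\le m,\\
0&\text{if }t>m.
\end{cases}
\end{equation}
In particular, $f_{k,k}(x_m(z))=z(k)$ for every $k\in I$.

\section{Characterizing quasi-reflexive Banach spaces}\label{sec: main}

Here is the full form of the characterization.

\begin{theorem}\label{thm: main}
For a Banach space $X$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $X$ is quasi-reflexive.
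\item[$(ii)$] For every equivalent norm and every $\e>0$ there is a linear projection of $\Xss$ onto $X$ of norm at most $3+\e$.
\item[$(iii)$] For every equivalent norm and every $\e>0$ the space $X$ is $(3+\e)$-isomorphic to a dual space.
\item[$(iv)$] There is $C\ge1$ such that, for every equivalent norm, $X$ is a $C$-Lipschitz retract of $\Xss$.
\item[$(v)$] There is a modulus $\omega$ such that, for every equivalent norm, $X$ admits an $\omega$-retraction.
\end{itemize}
\end{theorem}

We shall deduce it from Propositions~\ref{prop: upper} and~\ref{prop: renorming}. The first of them is the standard half.

\begin{proposition}\label{prop: upper}
Let $X$ be quasi-reflexive and $\e>0$. Then there is a linear projection $P$ of $\Xss$ onto $X$ with $\|P\|\le3+\e$, and $X$ is $(3+\e)$-isomorphic to a dual space.
\end{proposition}

\begin{proof}
We may assume that $Z:=\Xss/X$ is non-zero. Fix $\delta\in(0,1)$ and a finite $\delta$-net $\{z_i\}$ in the unit sphere of $Z$. This net spans $Z$. Choose $a_i\in\Xss$ with $qa_i=z_i$ and $\|a_i\|\le1+\delta$, let $E$ be their linear span, and let $U\colon E\to X$ be given by the principle of local reflexivity.

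Since $a-Ua=0$ for $a\in E\cap X$, the formula $L(qa):=a-Ua$, $a\in E$, defines a linear map $L\colon Z\to\Xss$ with $qL=\mathrm{Id}_Z$. We have
\[
\|L\|\le\max_i\|Lz_i\|+\delta\|L\|\le(2+\delta)(1+\delta)+\delta\|L\|,
\]
so $\|L\|\le2+\e$ if $\delta$ is small. Then $P:=\mathrm{Id}-Lq$ is the required projection.

The kernel of $P$ is finite-dimensional, hence weak$^\ast$ closed, and so $\Xss/\ker P$ is a dual space. The natural map $X\to\Xss/\ker P$ is onto, and $\|x\|/\|P\|\le\|x+\ker P\|\le\|x\|$ for all $x\in X$.
\end{proof}

The second proposition supplies the norms. There are only countably many of them, which will matter in Section~\ref{sec: sums}.

\begin{proposition}\label{prop: renorming}
Let $X$ be a Banach space which is not quasi-reflexive, and let $l,n\in\N$. Then there is an equivalent norm $\nn{\cdot}$ on $X$ with the following property. If $(X,\nn{\cdot})$ admits an $\omega$-retraction, then
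\begin{equation}\label{eq: modulus}
\omega(2/l)+l\,\omega(1/n)+l/n\ge1/2.
\end{equation}
\end{proposition}

We isolate the combinatorial part of the proof in a lemma. Two sets $B=\{b_1<\dots<b_n\}$ and $B'=\{b'_1<\dots<b'_n\}$ are said to \emph{interlace} if $b_1<b_1'<b_2<\dots<b_n<b_n'$.

\begin{lemma}\label{lem: ramsey}
For all $l,n\in\N$ there is $M\in\N$ with the following property. Let $\alpha,\beta\ge0$, and let numbers $G(B;c,d)\in[-l,l]$ be given for all $n$-element sets $B\subset[M]$ and all $c\le d$ in $[M]$. Assume that
\begin{enumerate}
\item[$(a)$] $G(B;c,c)\ge1-\alpha$ whenever $c<\min B$;
\item[$(b)$] $G(B;c,d)=0$ whenever $c<\min B$ and $\max B<d$;
\item[$(c)$] if $c_1<d_1<\dots<c_n<d_n$, then
\[
\sum_{i=1}^n|G(B;c_i,c_i)-G(B;c_i,d_i)|\le l;
\]
\item[$(d)$] if $B$ and $B'$ interlace and $c<d_1<d_1'<\dots<d_n<d_n'$, then the function $D(d):=G(B;c,d)-G(B';c,d)$ satisfies
\[
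\sum_{i=1}^n|D(d_i)-D(d_i')|\le\beta.
\]
\end{enumerate}
Then $\alpha+\beta+l/n\ge1/2$.
\end{lemma}

\begin{proof}
Put $\delta:=1/(8n+4)$ and split $[-l,l]$ into finitely many intervals of length at most $\delta$, say $N$ of them. Let $M$ be given by Ramsey's theorem for subsets of size $n+2$, for $N^{n+2}$ colours, and for a homogeneous set of size $4n+1$. Note that $M$ depends only on $l$ and $n$.

For $A=\{a_0<a_1<\dots<a_{n+1}\}\subset[M]$ define
\begin{align*}
\gamma(A)&:=G(A\setminus\{a_0,a_1\};a_0,a_0),\\
g_i(A)&:=G(A\setminus\{a_0,a_{i+1}\};a_0,a_{i+1})\qquad(0\le i\le n).
\end{align*}
Colour $A$ by the list of intervals containing these $n+2$ numbers, and let $H$ be a homogeneous set with $4n+1$ elements. Let $\gamma,g_0,\dots,g_n$ be the values at one fixed $(n+2)$-element subset of $H$. By $(a)$ and $(b)$,
\begin{equation}\label{eq: ends}
\gamma\ge1-\alpha\qquad\text{and}\qquad g_n=0.
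\end{equation}
Homogeneity has the following consequence. Let $c<d$ belong to $H$, let $B\subset H\setminus\{d\}$ be an $n$-element set with $c<\min B$, and suppose that exactly $i$ elements of $B$ are smaller than $d$. Then $|G(B;c,d)-g_i|\le\delta$. If $i=0$, then also $|G(B;c,c)-\gamma|\le\delta$.

First choose $c_1<d_1<\dots<c_n<d_n$ in $H$ and an $n$-element set $B\subset H$ with $d_n<\min B$. Every term of the sum in $(c)$ is at least $|\gamma-g_0|-2\delta$. Therefore
\begin{equation}\label{eq: first}
|\gamma-g_0|\le l/n+2\delta.
\end{equation}

Next, enumerate $H$ as
\[
c<d_1<b_1<d_1'<b_1'<d_2<b_2<\dots<d_n<b_n<d_n'<b_n',
\]
and put $B:=\{b_1,\dots,b_n\}$ and $B':=\{b_1',\dots,b_n'\}$. Below $d_i$ there are $i-1$ elements of each of these sets, so $|D(d_i)|\le2\delta$. Below $d_i'$ there are $i$ elements of $B$ and $i-1$ elements of $B'$, so $|D(d_i')-(g_i-g_{i-1})|\le2\delta$. Now $(d)$ yields
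\begin{equation}\label{eq: second}
|g_0-g_n|\le\sum_{i=1}^n|g_i-g_{i-1}|\le\beta+4n\delta.
\end{equation}
Combining \eqref{eq: ends}, \eqref{eq: first} and \eqref{eq: second}, we get
\[
1-\alpha\le l/n+\beta+(4n+2)\delta=l/n+\beta+1/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: renorming}]
Take $M$ from Lemma~\ref{lem: ramsey} and a system from Lemma~\ref{lem: system} with $I=\N$. For $x\in X$ put
\[
p(x):=\sup_{k}|f_{k,k}(x)|,\qquad
v(x):=\sup\sum_{i=1}^n|f_{j_i,s_i}(x)-f_{j_i,t_i}(x)|,
\]
where the second supremum is taken over all $s_1<t_1<\dots<s_n<t_n$ and all $j_i\le s_i$. These are continuous seminorms, so
\[
\nn{x}:=\max\Big\{\frac{\|x\|}{4lM},\ p(x),\ \frac{v(x)}{l}\Big\}
\]
is an equivalent norm on $X$. For $k\le s<t$ we have $|f_{k,s}(x)-f_{k,t}(x)|\le v(x)$. Taking the limit in $t$ along $\U$ and using Lemma~\ref{lem: system}(c), we obtain
\begin{equation}\label{eq: bounded}
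|f_{k,s}(x)|\le v(x)\le l\,\nn{x}\quad\text{for all }k\le s.
\end{equation}

\emph{Step 1: estimates in the bidual.} Let $z\in c_{00}(\N)$ have at most $M$ non-zero coordinates, and let $m,m'\ge\max\supp(z)$. Clearly $\|x_m(z)\|\le4M\|z\|_\infty$. By \eqref{eq: values},
\[
p(x_m(z))=\|z\|_\infty\qquad\text{and}\qquad p(x_{m'}(z)-x_m(z))=0.
\]
Also by \eqref{eq: values}, the $i$-th term of a sum defining $v(x_m(z))$ vanishes unless $s_i\le m<t_i$. This happens for at most one $i$, so $v(x_m(z))\le\|z\|_\infty$. It follows that
\[
\nn{x_m(z)}\le\|z\|_\infty\qquad\text{and}\qquad
\nn{x_{m'}(z)-x_m(z)}\le\frac2l\|z\|_\infty.
\]
The bidual norm is weak$^\ast$ lower semicontinuous, and hence
\begin{equation}\label{eq: bidual}
\nn{Sz}\le\|z\|_\infty\qquad\text{and}\qquad
\nn{Sz-x_m(z)}\le\frac2l\|z\|_\infty.
\end{equation}

\emph{Step 2: applying the retraction.} Let $r$ be an $\omega$-retraction for $(X,\nn{\cdot})$. If $z$ is as in Step~1 and $\|z\|_\infty\le1$, then $F(z):=r(Sz)$ is a well-defined element of $X$ with $\nn{F(z)}\le1$. Since $r$ fixes $x_m(z)$, \eqref{eq: bidual} gives $\nn{F(z)-x_m(z)}\le\omega(2/l)$. In particular,
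\begin{equation}\label{eq: diagonal}
|f_{k,k}(F(z))-z(k)|\le\omega(2/l)\quad\text{for all }k\in\N.
\end{equation}
If $z'$ is another such vector and $z-z'$ has at most $M$ non-zero coordinates, then \eqref{eq: bidual} applied to $z-z'$ gives
\begin{equation}\label{eq: edges}
v(F(z)-F(z'))\le l\,\omega(\|z-z'\|_\infty).
\end{equation}

\emph{Step 3: the finite configuration.} For an increasing tuple $\bar k=(k_1,\dots,k_M)$ of natural numbers and $B=\{b_1<\dots<b_n\}\subset[M]$ put
\[
z_{B,\bar k}:=\frac1n\sum_{i=1}^n\mathbf 1_{\{k_1,k_2,\dots,k_{b_i}\}}.
\]
This vector has supremum norm one and is supported in $\{k_1,\dots,k_M\}$. For $c\le d$ in $[M]$ define
\[
G(B;c,d):=\lim_{k_1,\U}\ \lim_{k_2,\U}\cdots\lim_{k_M,\U}\ f_{k_c,k_d}\big(F(z_{B,\bar k})\big).
\]
As $\U$ is free, only increasing tuples matter here. By \eqref{eq: bounded} the limits exist and lie in $[-l,l]$. The iterated limit is linear, preserves inequalities and commutes with absolute values. We check the hypotheses of Lemma~\ref{lem: ramsey} with $\alpha:=\omega(2/l)$ and $\beta:=l\,\omega(1/n)$.

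If $c<\min B$, then $z_{B,\bar k}(k_c)=1$, and so $(a)$ follows from \eqref{eq: diagonal}.

If $c<\min B$ and $\max B<d$, then both $k_c$ and the vector $F(z_{B,\bar k})\in X$ are determined by $k_1,\dots,k_{d-1}$. The limit in $k_d$ is therefore zero by Lemma~\ref{lem: system}(c). This proves $(b)$.

Condition $(c)$ follows from $v(F(z_{B,\bar k}))\le l$, on taking $j_i=s_i=k_{c_i}$ and $t_i=k_{d_i}$ in the definition of $v$.

If $B$ and $B'$ interlace, then $n(z_{B',\bar k}-z_{B,\bar k})$ is the sum of the indicators of the pairwise disjoint sets $\{k_{b_i+1},\dots,k_{b_i'}\}$. Hence $\|z_{B,\bar k}-z_{B',\bar k}\|_\infty=1/n$. Condition $(d)$ now follows from \eqref{eq: edges}, on taking $j_i=k_c$, $s_i=k_{d_i}$ and $t_i=k_{d_i'}$.

The conclusion of Lemma~\ref{lem: ramsey} is exactly \eqref{eq: modulus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Quasi-reflexivity does not depend on the choice of an equivalent norm, so $(i)$ implies $(ii)$ and $(iii)$ by Proposition~\ref{prop: upper}. The implication $(ii)\implies(iv)$ is clear, $(iii)\implies(iv)$ is Remark~\ref{rem: elementary}(b), and $(iv)\implies(v)$ is Remark~\ref{rem: elementary}(a).

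$(v)\implies(i)$. Given $\omega$, choose $l$ with $\omega(2/l)<1/4$, and then $n$ with $l\,\omega(1/n)+l/n<1/4$. Then \eqref{eq: modulus} fails. If $X$ were not quasi-reflexive, Proposition~\ref{prop: renorming} would give an equivalent norm admitting no $\omega$-retraction.
\end{proof}

The theorem also shows that a non-quasi-reflexive space can be moved far away from all dual spaces in the Lipschitz sense.

\begin{corollary}\label{cor: duals}
Let $X$ be a Banach space which is not quasi-reflexive, and let $C\ge1$. Then $X$ has an equivalent norm such that $\Lip(g)\Lip(h)>C$ whenever $W$ is a Banach space and $g\colon X\to W^\ast$, $h\colon W^\ast\to X$ are Lipschitz maps with $h\circ g=\mathrm{Id}_X$.
\end{corollary}

\begin{proof}
Choose a norm for which $X$ is not a $C$-Lipschitz retract of $\Xss$. We extend $g$ in the usual way. Direct the pairs $(E,\delta)$, where $E\subset\Xss$ is finite-dimensional and $\delta\in(0,1)$, by letting $E$ increase and $\delta$ decrease. Let $U_{E,\delta}$ be given by local reflexivity. For $a\in\Xss$ let $\tilde g(a)$ be the weak$^\ast$ limit of the bounded net $g(U_{E,\delta}a)$ along a fixed ultrafilter refining the order filter. Then $\tilde g$ extends $g$ and $\Lip(\tilde g)\le\Lip(g)$. So $h\circ\tilde g$ is a retraction of $\Xss$ onto $X$ with Lipschitz constant at most $\Lip(g)\Lip(h)$.
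\end{proof}

\section{Retractions in direct sums}\label{sec: sums}

Being a uniform retract of the bidual is an isomorphic invariant, so no single renorming can destroy it. A sum of renormings can.

\begin{proposition}\label{prop: sums}
A Banach space $X$ is not quasi-reflexive if and only if there is a sequence $(X_i)$ of spaces isomorphic to $X$ such that, for $Y:=\ell_2(X_i)$, the ball $B_Y$ is not a uniform retract of $B_{Y^{\ast\ast}}$. In this case $Y$ is not a uniform retract of $Y^{\ast\ast}$ either.
\end{proposition}

\begin{proof}
Suppose that $X$ is not quasi-reflexive. Let $(X_i)$ list the renormings given by Proposition~\ref{prop: renorming}, one for each pair $(l,n)\in\N^2$. If $Y$ admitted an $\omega$-retraction, then so would every $X_i$, by Remark~\ref{rem: elementary}(c). Thus \eqref{eq: modulus} would hold for all $l$ and $n$. We saw in the proof of Theorem~\ref{thm: main} that no modulus has this property. The last assertion follows from Remark~\ref{rem: elementary}(a).

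Conversely, let $X$ be quasi-reflexive and let each $X_i$ be isomorphic to $X$. By Proposition~\ref{prop: upper}, each $X_i$ is $4$-complemented in its bidual. Hence $Y$ is complemented in $Y^{\ast\ast}=\ell_2(X_i^{\ast\ast})$, and $B_Y$ is a Lipschitz retract of $B_{Y^{\ast\ast}}$.
\end{proof}

\begin{example}\label{ex: separable duals}
There is a Banach space $Y$ such that $Y^{\ast\ast}/Y$ is reflexive and all the iterated duals of $Y$ are separable, but $B_Y$ is not a uniform retract of $B_{Y^{\ast\ast}}$.

Indeed, for $X:=\ell_2(J)$ the quotient $\Xss/X$ is isomorphic to $\ell_2$. Let $Y=\ell_2(X_i)$ be given by Proposition~\ref{prop: sums}. Then $Y$ is separable, and
\[
Z:=Y^{\ast\ast}/Y=\ell_2(X_i^{\ast\ast}/X_i)
\]
is separable and reflexive. Hence $Y^{\ast\ast}$ and $Y^\ast$ are separable. Moreover, $Y^{\ast\ast\ast}$ is isomorphic to $Y^\ast\oplus Z^\ast$, and dualizing this repeatedly shows that all higher duals are separable.
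\end{example}

\section{Optimality of the constant $3$}\label{sec: three}

We now show that the bound of Proposition~\ref{prop: upper} is almost attained by a renorming of every quasi-reflexive space of large order.

\begin{theorem}\label{thm: three}
Let $n\ge2$ and let $X$ be a Banach space with $\dim\Xss/X\ge n$. Then $X$ has an equivalent norm for which every linear projection of $\Xss$ onto $X$ has norm at least $3-4/(n-1)$.
\end{theorem}

\begin{proof}
Take a system from Lemma~\ref{lem: system} with $I=[n]$, and keep the notation \eqref{eq: S} for $z\in\R^n$. With $(\xi_i)$ the standard basis of $\R^n$, let
\[
V:=\{(\xi_i\pm\xi_j)/\sqrt2:\ 1\le i<j\le n\}.
\]
This set consists of $n(n-1)$ Euclidean unit vectors, and $|\langle u,w\rangle|\le1/2$ for distinct $u,w\in V$. Choose distinct integers $\tau_u>n$, $u\in V$, let $m_0$ be the largest of them, and put
\[
y_u:=x_{1,\tau_u}-x_{1,\tau_u-1},\qquad h_u:=f_{1,\tau_u}.
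\]
By Lemma~\ref{lem: system}(b), we have $h_w(y_u)=\delta_{uw}$, and $f_{k,t}(y_u)=0$ for $t>m_0$. Also $h_w(x_m(z))=z(1)$ for all $m\ge m_0$. Define
\[
g_{u,t}:=h_u+2\sum_{k=1}^nu(k)f_{k,t}\qquad(u\in V,\ t>m_0),
\]
and consider the equivalent norm
\[
\nn{x}:=\max\Big\{\frac{\|x\|}{20},\ \sum_{w\in V}|h_w(x)|,\ \sup_{w\in V,\,t>m_0}|g_{w,t}(x)|\Big\}.
\]

Let $u\in V$, $m_0\le m<m'$, and $x:=-y_u+x_{m'}(u)-x_m(u)$. Then $\|x\|\le8+8\sqrt2<20$ and $h_w(x)=-\delta_{uw}$. Moreover, $g_{w,t}(x)$ equals $-\delta_{uw}+2\langle u,w\rangle$ if $m<t\le m'$, and $-\delta_{uw}$ otherwise. Hence $\nn{x}\le1$. Passing to the limit in $m'$, we see that
\[
a_{u,m}:=-y_u+Su-x_m(u)
\]
satisfies $\nn{a_{u,m}}\le1$.

Let $P$ be a linear projection of $\Xss$ onto $X$. We may assume that $\nn{P}\le3$. Consider the square matrix $A$ with entries
\[
A_{wu}:=h_w(PSu)-u(1)\qquad(w,u\in V).
\]
The right-hand side is linear in $u\in\R^n$, so $A$ has rank at most $n$. Since $Pa_{u,m}=-y_u+PSu-x_m(u)$, we have
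\[
h_w(Pa_{u,m})=-\delta_{uw}+A_{wu},
\]
and therefore $\sum_w|A_{wu}|\le4$ for every $u$. Thus $A$ has at most $n$ non-zero eigenvalues, counted with multiplicity, and each has modulus at most $4$. Its trace is then at most $4n$, so there is $u\in V$ with $A_{uu}\le4/(n-1)$.

For this $u$ and every $t>m_0$, \eqref{eq: values} gives
\[
g_{u,t}(Pa_{u,t})=-1+A_{uu}+2\sum_{k=1}^nu(k)f_{k,t}(PSu)-2.
\]
Since $PSu\in X$, the sum tends to $0$ along $\U$ by Lemma~\ref{lem: system}(c). We conclude that $\nn{P}\ge3-A_{uu}\ge3-4/(n-1)$.
\end{proof}

The direct sum of $n$ copies of $J$ is quasi-reflexive of order $n$. Together with Remark~\ref{rem: elementary}(b), this gives the following.

\begin{corollary}
The number $3$ cannot be lowered in condition $(ii)$ or in condition $(iii)$ of Theorem~\ref{thm: main}.
\end{corollary}

\section{Remarks and open questions}\label{sec: questions}

For a Banach space $X$, let $\Lambda(X)$ be the supremum, over all equivalent norms, of the infimum of the norms of the projections of $\Xss$ onto $X$. We have shown that $\Lambda(X)=\infty$ unless $X$ is quasi-reflexive, and that
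\[
3-\frac{4}{n-1}\le\Lambda(X)\le3
\]
if $X$ is quasi-reflexive of order $n\ge2$. The lower estimate is only meant for large $n$.

\begin{ques}
For quasi-reflexive $X$, does $\Lambda(X)$ depend only on the order of $X$? If so, what is its exact value?
\end{ques}

The proof of Theorem~\ref{thm: three} uses a trace, so it does not apply to non-linear retractions. Proposition~\ref{prop: upper} shows that every $C>3$ works in Theorem~\ref{thm: main}$(iv)$, but we do not know whether this is best possible.

\begin{ques}
Is there $C<3$ such that every quasi-reflexive Banach space is a $C$-Lipschitz retract of its bidual?
\end{ques}

Finally, in Example~\ref{ex: separable duals} the quotient $Y^{\ast\ast}/Y$ is an $\ell_2$-sum of spaces isomorphic to $\ell_2$, with no control on the isomorphism constants.

\begin{ques}
Let $Y$ be a Banach space such that $Y^{\ast\ast}/Y$ is isomorphic to $\ell_2$. Must $Y$ be a Lipschitz retract of $Y^{\ast\ast}$?
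\end{ques}

\end{document}
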